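\documentclass[12pt,twoside]{article}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\noindent\textsc{Proof}.}{\hfill$\boxtimes$\medskip}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\ve}{\varepsilon}
\newcommand{\bad}{\mathbf{Bad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{The inhomogeneous theorems of Gallagher and Khintchine
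for absolutely friendly measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\footnotesize
The zero--one laws of Khintchine and Gallagher can fail for very regular fractal
measures, and the known positive results rest on self-similarity or on large
dimension. We show that in the inhomogeneous theory neither is needed. Let $\mu$
be an arbitrary absolutely friendly measure on $\R^n$; it may, for instance, be
carried by badly approximable points. Our first theorem is that Gallagher's
multiplicative zero--one law holds for $\mu$ and every shift $\theta$ whose
coordinates avoid a set of Hausdorff dimension zero. The second is that
Khintchine's theorem holds for $\mu$, with any weights, for every $\theta$
outside a set of dimension zero. The exceptional sets depend on $\mu$ alone, and
they can be residual. The third is that the set $\bad(\theta)$ of
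inhomogeneously badly approximable points is $\mu$-null for all but countably
many $\theta$, which is best possible. The main new tool is an elementary
information-theoretic inequality that takes the place of Bourgain's projection
theorem.}
\end{abstract}

\section{Multiplicatively well approximable points on fractals}

By an {\em approximating function} we mean a non-increasing function
$\psi:\N\to(0,\infty)$, and we write $\|x\|:=\dist(x,\Z)$. Given $\psi$ and a
{\em shift} $\theta\in\R^n$, let $\cS^\times_n(\psi;\theta)$ be the set of
$x\in\R^n$ for which
$$
\|qx_1-\theta_1\|\cdots\|qx_n-\theta_n\|<\psi(q)
$$
has infinitely many solutions $q\in\N$. This set is Lebesgue null if
$\sum\psi(q)\log^{n-1}q$ converges and is of full measure otherwise. For $n=1$
this is the theorem of Khintchine and Sz\"usz. For $n\ge2$ it is due to Gallagher
\cite{Gal} when $\theta=0$ and to Chow and Technau \cite{CT} in general.
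Beresnevich and Velani \cite{BV} asked for the Hausdorff measure of
multiplicatively approximable sets and of their intersections with manifolds, and
determined it for the plane and for planar curves; see \cite{HS,BDY} for later
developments. Here we confine $x$ to a fractal.

The standard class of measures for this purpose was introduced by Kleinbock,
Lindenstrauss and Weiss \cite{KLW} and named in \cite{PV}. A compactly supported
Borel probability measure $\mu$ on $\R^n$ is {\em absolutely friendly} if there
are $C,\alpha>0$ such that
\begin{equation}\label{af}
\begin{gathered}
\mu(B(x,2\rho))\le C\mu(B(x,\rho)),\\
\mu\{y\in B(x,\rho):\dist(y,\cL)\le\ve\rho\}\le C\ve^\alpha\mu(B(x,\rho))
\end{gathered}
\end{equation}
for all $x\in\supp\mu$, $0<\rho\le1$, $\ve>0$ and all affine hyperplanes $\cL$.
Examples are all Ahlfors regular measures of dimension greater than $n-1$, the
natural measures on irreducible self-similar sets with the open set condition,
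and products of these. For any such $\mu$ and any $\theta$, the set
$\cS^\times_n(\psi;\theta)$ is $\mu$-null when $\psi(q)=q^{-1-\ve}$
\cite{KLW,BV10}.

The question of which measures obey the exact zero--one law was raised in
\cite{KLW}. After work of Khalil and Luethi \cite{KL} and others, Khintchine's
theorem was established for self-similar measures by B\'enard, He and Zhang
\cite{BHZ1,BHZ2}, and Shao \cite{Shao} has treated images of such measures. Chow
and Yu \cite{CY} obtained homogeneous and inhomogeneous analogues of Gallagher's
theorem for sufficiently large missing-digit fractals. None of this can extend to
all absolutely friendly measures and all shifts. Already on the line there are
such measures carried by badly approximable numbers, and others that are governed
by a different series \cite{FSU}. What one can ask is the following.

\medskip

\textbf{Problem 1:} \textit{Given an arbitrary absolutely friendly measure $\mu$,
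for how many shifts $\theta$ can Gallagher's theorem fail?}

\medskip

\noindent The answer is that failure is extremely rare, however $\mu$ is chosen.

\begin{theorem}\label{t1}
Let $n\ge1$ and let $\mu$ be an absolutely friendly measure on $\R^n$. There are
sets $E_0\subset\R$ and $E\subset\R^n$, both of Hausdorff dimension zero, with
the following property. If $\theta_1,\dots,\theta_n\notin E_0$, then for every
approximating function $\psi$
$$
\mu\big(\cS^\times_n(\psi;\theta)\big)=
\left\{\begin{array}{ll}
0&\text{if}\quad\sum_{q=1}^\infty\psi(q)\log^{n-1}q<\infty,\\[2ex]
1&\text{if}\quad\sum_{q=1}^\infty\psi(q)\log^{n-1}q=\infty.
\end{array}\right.
$$
Moreover, the divergence statement holds for every $\theta\notin E$.
\end{theorem}

\noindent{\em Remark 1.1.} The measure need have no invariance or Fourier decay,
and its dimension may be arbitrarily small. The sets $E_0$ and $E$ do not depend
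on $\psi$. By comparison, averaging over the shift as in Kurzweil's theory
\cite{Kur} can only reach Lebesgue almost every $\theta$, one $\psi$ at a time.
The case $n=1$ of the theorem is already new.

\medskip

\noindent{\em Remark 1.2.} The exceptional set can be residual, so Hausdorff
dimension cannot be replaced by packing dimension. Let $n=1$ and let $\mu$ be the
normalised Hausdorff measure on the numbers in $[0,1]$ with partial quotients at
most $2$. Then $\|qx\|\ge c/q$ on $\supp\mu$. A residual set of $\theta$
satisfies $\|b\theta\|<e^{-2b^3}$ for infinitely many integers $b=b_1<b_2<\cdots$.
For large $b$ and $q\le e^{b^3}$ we have
$b\|qx-\theta\|\ge\|bqx\|-\|b\theta\|\ge c/(2bq)$. Put $\psi(q)=c/(2b_m^2q)$ for
$b_{m-1}^3<\log q\le b_m^3$. Then $\sum\psi(q)=\infty$, and yet
$\cS_1^\times(\psi;\theta)$ misses $\supp\mu$.

\medskip

\noindent{\em Remark 1.3.} The proof passes from positive dimension to almost
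full dimension, and from there to equidistribution. This scheme goes back to
Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and is also followed in
\cite{BHZ1,BHZ2}. In those papers there is a random walk, and the middle step
uses Bourgain's projection theorem. We have no random walk, and we use
Proposition~\ref{p1} below instead. It exploits a shear, as do the high entropy
method of Einsiedler and Katok \cite{EK} and the drift argument of Benoist and
Quint \cite{BQ}, and it adds up information across scales in the manner of
Hochman \cite{Hoch}. The initial positive dimension comes from subtracting two
inhomogeneous solutions, a device taken from \cite{BV10,BV}.

\subsection{Proof of Theorem \ref{t1}}

We first show that, for all but a few $\theta$, the $\mu$-probability that
$\theta$ lies in a target built from the orbit $\{qx\}$ is essentially the mean
volume of the target (Proposition~\ref{p3}). We then deduce a zero--one law for
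general families of boxes (Proposition~\ref{p4}), of which the theorem is a
special case.

The measure $\mu$ is fixed from now on. Constants implied by $\ll$, $\asymp$ and
$O(\cdot)$ depend only on $\mu$ and $n$ unless other data have been fixed. We
write $\T^n=\R^n/\Z^n$ and $|A|$ for the Haar measure of $A\subset\T^n$, and we
regard shifts as points of $\T^n$. For $A\subset\R^n\times\T^n$ we put
$A_x=\{\theta:(x,\theta)\in A\}$.

\subsubsection{Cubes and lattices}

By \cite[Theorem 2.1]{KRS} there are nested finite Borel partitions $\cB_\ell$
$(\ell\ge0)$ of $\supp\mu$ into {\em cubes}. Each $B\in\cB_\ell$ has diameter
$\ll2^{-\ell}$ and contains a ball of the metric space $\supp\mu$ of radius
$\gg2^{-\ell}$. Let $\cB_\ell(x)$ be the cube containing $x$, and let $\mu_B$ be
the normalised restriction of $\mu$ to $B$. By \eqref{af},
\begin{equation}\label{decay}
\mu_B\{x:\dist(x,\cL)\le\ve2^{-\ell}\}\ll\ve^\alpha\qquad(B\in\cB_\ell).
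\end{equation}
In particular, a linear function $x\mapsto a\cdot x$ has variance
$\gg4^{-\ell}|a|^2$ under $\mu_B$.

For $t=(t_1,\dots,t_n)\in[0,\infty)^n$ we always write
$$
T=t_1+\dots+t_n,\qquad t^*=\max_kt_k,\qquad t_*=\min_kt_k,
$$
and we define the unimodular lattice
$$
\Lambda_t(x)=\big\{(2^{-T}q,\,2^{t_1}(qx_1-p_1),\dots,2^{t_n}(qx_n-p_n)):
(q,p)\in\Z^{n+1}\big\}.
$$
Let $N(x;Q,\delta)$ be the number of $(q,p)\in\Z^{n+1}$ with $|q|\le Q$ and
$|qx_k-p_k|\le\delta_k$ for all $k$.

\begin{lemma}\label{l1}
After decreasing $\alpha\le1$ if necessary, the following hold.
\begin{itemize}
\item[\rm(a)] For all $t\in[0,\infty)^n$ and $\ve>0$, the set of $x$ for which
$\Lambda_t(x)$ has a non-zero vector of length at most $\ve$ has $\mu$-measure
$\ll\ve^\alpha$.
\item[\rm(b)] For $M_1,\dots,M_n\ge1$ and $\rho>0$, the set of $x$ for which some
non-zero $m\in\Z^n$ satisfies $\|m\cdot x\|\le\rho$ and $|m_k|\le M_k$ for all
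$k$ has $\mu$-measure $\ll(\rho M_1\cdots M_n)^\alpha$.
\item[\rm(c)] For $Q,\lambda\ge1$ and $0<\delta_k\le1$, we have
$N(x;Q,\delta)\ll Q\delta_1\cdots\delta_n+\lambda$ outside a set of $\mu$-measure
$\ll\lambda^{-\alpha}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is the quantitative non-divergence estimate of \cite[Theorem 4.3]{KLW},
applied as in \cite[\S4]{KW} on finitely many balls covering $\supp\mu$. It is
uniform in $t$ for the following reason. The image of a non-zero integer
multivector of degree at most $n$ has coordinates that are affine in $x$. One of
them is a non-zero affine function with integer coefficients multiplied by a
factor at least $1$, and so its supremum over the part of $\supp\mu$ in each ball
is $\gg1$.

For (b), we may assume that $\ve:=(\rho\prod M_k)^{1/(n+1)}<1$. Put
$2^{t_k}=M_k/\ve$. A solution $m$ gives a vector of length $\ll\ve$ in the dual
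of $\Lambda_t(x)$. By Minkowski's theorem $\Lambda_t(x)$ then has a non-zero
vector of length $\ll\ve^{1/n}$, and (a) applies.

For (c), increase $Q$ if necessary so that $\rho^{n+1}:=Q\prod\delta_k\ge\lambda$,
and put $2^{t_k}=\rho/\delta_k$. Then $N$ counts the points of $\Lambda_t(x)$ in
$[-\rho,\rho]^{n+1}$. This number is $\ll\rho^{n+1}$ unless the last successive
minimum exceeds $\rho$. In that case the first minimum is $\ll\rho^{-1/n}$, and
(a) applies again.
\end{proof}

\subsubsection{An uncertainty inequality}

Fix integers $J_1,\dots,J_n\ge j_0\ge0$ and put $j_1=\max J_k$. For
$j_0\le j\le j_1$ let $\varphi_j$ be the density on $\T^n$ of the random point
$(2^{-\min(j,J_k)}C_k)_{k\le n}$, where the $C_k$ are independent with the
standard Cauchy density $1/\pi(1+z^2)$. The following properties are inherited
from that density:
\begin{equation}\label{ker}
\varphi_j(y+2^{-j}z)\ll(1+|z|)^{2n}\varphi_j(y),\qquad
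|\nabla\varphi_j|\ll2^j\varphi_j,\qquad|\nabla^2\varphi_j|\ll4^j\varphi_j.
\end{equation}
Also, if a measure $\omega$ gives mass at most $a$ to every box with sides
$2^{-\min(j,J_k)}$, then
\begin{equation}\label{conv}
\omega*\varphi_j\ll a\textstyle\prod_k2^{\min(j,J_k)}.
\end{equation}

The next result says that if the law of $qx+\theta$ is concentrated, then $x$ and
$qx+\theta$ reveal the leading digits of $q$.

\begin{proposition}\label{p1}
Let $\nu$ be a finitely supported probability measure on $\T^n$, and let
$(X,\Theta)$ be a random point whose law is at most $M\,\mu\times\nu$, where
$M\ge2$. Let $q$ be uniform on $\{0,\dots,2^i-1\}$ and let $W$ have density
$\varphi_{j_1}$, with $(X,\Theta)$, $q$ and $W$ independent. Put
$$
Y=qX+\Theta+W\in\T^n,\qquad u=2^{-i}q,\qquad V=\Var(u\,|\,X,Y),
$$
and let $p(\,\cdot\,|X)$ be the density of $Y$ given $X$. Suppose that almost
surely
\begin{equation}\label{start}
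2^{-i}\sum_{0\le h<2^i}\varphi_{j_0}(y-hX)\le A\qquad\text{for all }y.
\end{equation}
Then for every $\ve>0$
$$
\E\big[V\log^+p(Y|X)\big]\le\ve(j_1-j_0)+C_\ve\log M+\log A,
$$
where $C_\ve$ depends only on $\ve$ and $\mu$.
\end{proposition}

\begin{proof}
Let $K,L\ge2$ be integers, to be chosen at the end. Implied constants do not
depend on them. For $j_0<j\le j_1$ call the $k$-th coordinate {\em active} if
$J_k\ge j$. Let $Z_j$ have standard Cauchy entries in the active coordinates and
zeros elsewhere, these entries being independent of each other and of everything
else. Put
$$
Y_j=Y\quad(j\ge j_1),\qquad Y_{j-1}=Y_j+2^{-j}Z_j\quad(j_0<j\le j_1).
$$
The scale parameters of independent Cauchy variables add, so $Y_j-qX-\Theta$ has
density $\varphi_j$. Let $B_j=\cB_{i+j}(X)$ and let $\nu_j$ be the law of
$\Theta$ given $B_j$. For $d=0,1,2$ define the following functions of
$(x,y)\in\R^n\times\T^n$, which depend on $B_j$:
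$$
f_{j,d}(x,y)=2^{-i}\sum_{0\le h<2^i}(2^{-i}h)^d
\int\varphi_j(y-hx-\theta)\,d\nu_j(\theta),\qquad f_j=f_{j,0}.
$$
In Steps 1--5 the index $j\in(j_0,j_1]$ is fixed. We write $m_d=f_{j,d}/f_j$ and
$V_j=m_2-m_1^2$, and we use the normalised derivatives
$$
D_k=2^{-j}\,\partial/\partial y_k,\qquad D_k'=2^{-i-j}\,\partial/\partial x_k.
$$
By \eqref{ker}, the normalised derivatives of orders one and two of $m_d$ and of
$\log f_j$ are $O(1)$. Functions of $(x,y)$ that appear in an expectation without
arguments are evaluated at $(X,Y_j)$.

\medskip

\noindent{\em Step 1: decoupling $X$ from $\Theta$.} For $l>j_0$ put
$$
I_l=\E\log\frac{\PP(B_l\,|\,B_{l-1},\Theta)}{\mu_{B_{l-1}}(B_l)}\ge0.
$$
The relative entropy of the law of $(X,\Theta)$ with respect to $\mu\times\nu$ is
at most $\log M$. Writing $I(\cdot\,;\cdot)$ for mutual information, the chain
rule therefore gives
\begin{equation}\label{info}
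\sum_{l>j_0}I_l\le\log M,\qquad I(\Theta;B_l\,|\,B_{l-1})\le I_l,\qquad
I(\Theta;X\,|\,B_l)\le\log M.
\end{equation}
Let $\PP_j$ be the law obtained by keeping $(B_j,\Theta)$, drawing $X$ afresh
from $\mu_{B_j}$, and forming $Y_j$ and $Y_{j-1}$ from the new $X$. Its
expectation is denoted by $\E_j$. By Bayes' formula,
\begin{equation}\label{bayes}
\E_j[u^d\,|\,X,Y_j,Y_{j-1}]=m_d(X,Y_j).
\end{equation}

Put $\tau_j=2^{-L}+(I_{j+1}+\dots+I_{j+L})^{1/2}$. Suppose that
$\Psi(x,q,y,z)=O(1)$, and that $\Psi$ is $O(2^{i+j})$-Lipschitz in $x$ on each
cube of $\cB_{i+j}$. Then
\begin{equation}\label{swap}
\E\,\Psi(X,q,Y_j,Z_j)=\E_j\Psi(X,q,Y_j,Z_j)+O(\tau_j).
\end{equation}
Indeed, both expectations are averages over $(X,\Theta)$ of the function
$$
(x,\theta)\mapsto\E\int\Psi(x,q,y,Z_j)\,\varphi_j(y-qx-\theta)\,dy.
$$
By \eqref{ker} this varies by $O(2^{-L})$ as $x$ ranges over a cube of
$\cB_{i+j+L}$. The two laws of $(B_{j+L},\Theta)$ have relative entropy
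$I_{j+1}+\dots+I_{j+L}$, so Pinsker's inequality gives \eqref{swap}.

\medskip

\noindent{\em Step 2: the moments $m_d$ are almost locally constant.} The numbers
$$
e_l=\E\Var(u\,|\,B_l,Y_l)+\E\Var(u^2\,|\,B_l,Y_l)\in[0,2]
$$
are non-increasing, because $(B_{l-1},Y_{l-1})$ is a function of $(B_l,Y_l)$ and
independent noise. Put
$$
\eta_j=e_{j-1}-e_{j+L}+\tau_j,\qquad g_d=\E[u^d\,|\,B_{j-1},Y_{j-1}].
$$
Under $\PP_j$ we use $g_d$ for the same function of $(B_{j-1},Y_{j-1})$. By
\eqref{bayes} and \eqref{swap},
\begin{align*}
\E_j(m_d-g_d)^2&=\E_j(u^d-g_d)^2-\E_j(u^d-m_d)^2\\
&=\E(u^d-g_d)^2-\E(u^d-m_d)^2+O(\tau_j).
\end{align*}
Now $m_d(X,Y_j)$ is within $O(2^{-L})$ of a function of $(B_{j+L},Y_j)$. Hence
$\E(u^d-m_d)^2\ge\E\Var(u^d\,|\,B_{j+L},Y_{j+L})-O(2^{-L})$, and summing over
$d=1,2$ we obtain
\begin{equation}\label{const}
\E_j(m_d-g_d)^2\ll\eta_j\qquad(d=1,2).
\end{equation}

\medskip

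\noindent{\em Step 3: the density is flat wherever $u$ is uncertain.} Let
$\nabla$ consist of all the $D'_k$ together with the active $D_k$. Fix an integer
$l\ge0$. Working under $\PP_j$, draw $X'$ from $\mu_{B_{j+l}}$. Independently,
put $Y'=Y_j+2^{-j-l}U$, where $U$ is uniform on the cube $[-1,1]^n$ with its
inactive coordinates replaced by zero.

Given $B_j$, the triple $(X,Y_j,Y_{j-1})$ has density $f_j(x,y)\chi(y'-y)$, where
$\chi$ is the density of $2^{-j}Z_j$ on the torus of active coordinates. This
changes by a bounded factor when $x$ moves within $B_j$ and the active
coordinates of $y$ move by at most $2^{-j}$. So the law of $(X',Y',Y_{j-1})$ is
at most a constant multiple of the law of $(X,Y_j,Y_{j-1})$. By \eqref{const},
$$
\E_j\Var\big(m_d(X',Y')\,|\,X,Y_j,Y_{j-1}\big)\le\E_j(m_d(X',Y')-g_d)^2\ll\eta_j.
$$
Up to an error $O(4^{-l})$, the value $m_d(X',Y')$ equals its linear Taylor
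polynomial at $(X,Y_j)$. By \eqref{decay}, that polynomial has conditional
variance $\gg4^{-l}|\nabla m_d|^2$. Therefore
$\E_j|\nabla m_d|^2\ll4^l\eta_j+4^{-l}$. Optimising $l$, or using
$\nabla m_d=O(1)$ if $\eta_j>1$, we get $\E_j|\nabla m_d|\ll\eta_j^{1/4}$.

The definition of $f_{j,d}$ shows that $D_k'f_{j,d}=-D_kf_{j,d+1}$ for $d=0,1$.
Thus $f_jD_k'm_1=-D_k(m_2f_j)+m_1D_k(m_1f_j)$, which rearranges to the key
identity
\begin{equation}\label{key}
V_j\,D_k\log f_j=-D_k'm_1-D_km_2+m_1D_km_1.
\end{equation}
Let $D$ be the vector of the active $D_k$. We conclude that
\begin{equation}\label{flat}
\E_j\big[V_j\,|D\log f_j|\big]\ll\eta_j^{1/4}.
\end{equation}

\medskip

\noindent{\em Step 4: changing the kernel.} Let $f_j^-$ be defined like $f_j$,
with $\varphi_{j-1}$ in place of $\varphi_j$ but with the same $\nu_j$. Put
$\xi_j=\log f_j(X,Y_j)-\log f_j^-(X,Y_{j-1})$. We claim that
\begin{equation}\label{xi}
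\E[V\xi_j^+]\ll K^{-1/2}+K^{2n+1}\eta_j^{1/4}.
\end{equation}

For $|z|\le K$ put $\Gamma(z)=|D\log f_j|(X,Y_j+2^{-j}z)$. We have
$V=\Var(u\,|\,X,Y,Y_j)\le\E[(u-m_1)^2\,|\,X,Y,Y_j]$. So by \eqref{swap} and
\eqref{bayes},
$$
\E[V\Gamma(z)]\le\E[(u-m_1)^2\Gamma(z)]=\E_j[V_j\Gamma(z)]+O(\tau_j).
$$
The function $V_jf_j=\min_{a\in\R}(f_{j,2}-2af_{j,1}+a^2f_j)$ is a minimum of
non-negative combinations of translates of $\varphi_j$. It therefore satisfies
the first inequality in \eqref{ker}, and translating the variable of integration
$y$ gives $\E_j[V_j\Gamma(z)]\ll K^{2n}\E_j[V_j\Gamma(0)]$. Since
$\tau_j\le\eta_j$ and $V\Gamma(z)=O(1)$, it follows from \eqref{flat} that
\begin{equation}\label{gam}
\E[V\Gamma(z)]\ll K^{2n}\eta_j^{1/4}\qquad(|z|\le K).
\end{equation}

Let $Z'$ be an independent copy of $Z_j$ and put $Z=Z_j+Z'$. As $f_j^-$ is the
convolution of $f_j$ with the law of $2^{-j}Z'$, Jensen's inequality shows that
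$\xi_j$ is at most the average over $Z'$ of
$$
\log f_j(X,Y_j)-\log f_j(X,Y_j+2^{-j}Z).
$$
If $|Z|\le K$, this difference is at most $K\int_0^1\Gamma(\lambda Z)\,d\lambda$.
If $|Z|>K$, it is $\ll\log|Z|$ by \eqref{ker}. Now $Z$ is independent of
$(X,Y,Y_j)$, and $\E[1_{|Z|>K}\log|Z|]\ll K^{-1/2}$. So \eqref{xi} follows from
\eqref{gam}.

\medskip

\noindent{\em Step 5: changing the measure.} Put
$\xi_j'=\log f_j^-(X,Y_{j-1})-\log f_{j-1}(X,Y_{j-1})$ and
$\rho=d\nu_j/d\nu_{j-1}$. Let $\pi$ be the probability measure that gives
$\theta$ weight proportional to
$\nu_j(\theta)\sum_h\varphi_{j-1}(Y_{j-1}-hX-\theta)$. Then
$e^{-\xi_j'}\ge\int\rho^{-1}d\pi$, so $\xi_j'\le\int\log^+\rho\,d\pi$ by Jensen's
inequality. Replacing $X$ by any other point of $B_j$ changes each weight by a
bounded factor. Hence $\pi$ is at most a constant multiple of the law of $\Theta$
given $(B_j,Y_{j-1})$, and
\begin{equation}\label{xip}
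\E(\xi_j')^+\ll\E\log^+\rho(\Theta)\ll I_j+I_j^{1/2}.
\end{equation}
For the last inequality, note that $\E\log\rho(\Theta)\le I_j$ by \eqref{info},
while $\int\log^-\rho\,d\nu_j\le\int(1-\rho)^+d\nu_{j-1}$ is bounded by Pinsker's
inequality.

\medskip

\noindent{\em Step 6: summing over the scales.} We have
$$
\log p(Y|X)=\log\frac{p(Y|X)}{f_{j_1}(X,Y)}
+\sum_{j_0<j\le j_1}(\xi_j+\xi_j')+\log f_{j_0}(X,Y_{j_0}).
$$
The last term is at most $\log A$ by \eqref{start}. The first has expectation at
most $I(\Theta;X|B_{j_1})\le\log M$ by the data processing inequality, and its
negative part has expectation at most $1$. Put $H=j_1-j_0$. By \eqref{info} and
the monotonicity of $e_l$,
$$
\sum_j\eta_j\ll L+2^{-L}H+(LH\log M)^{1/2},\qquad
\sum_j(I_j+I_j^{1/2})\le\log M+(H\log M)^{1/2}.
$$
Since $V\le1$, it follows from \eqref{xi}, \eqref{xip} and H\"older's inequality
that $\E[V\log^+p(Y|X)]$ is at most $\log A$ plus a constant multiple of
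$$
K^{-1/2}H+K^{2n+1}H^{3/4}\big(L+2^{-L}H+(LH\log M)^{1/2}\big)^{1/4}
+\log M+(H\log M)^{1/2}.
$$
Choose $K$ and then $L$ large in terms of $\ve$. Young's inequality completes the
proof.
\end{proof}

\subsubsection{Thin targets are rarely hit}

Put $R=\lceil(2n+5)/\alpha\rceil$ and $C_0=nR+2$. From now on $t$ has
non-negative integer entries. For $s>0$ let
$$
P_x(s)=\big\{qx+z:\ q\in\Z,\ |q|\le2^{T-s},\ |z_k|\le2^{-t_k-s}\text{ for all }k
\big\}\subset\T^n.
$$
A {\em $t$-box} is a set $\{\theta:\|\theta_k-a_k\|\le2^{-t_k}\text{ for all }k\}$
with centre $a\in\T^n$. A set is {\em $t$-separated} if none of its points lies
in the $t$-box centred at another. Given $D\ge1$, we call $(t,s)$
{\em $D$-admissible} if
$$
s\in\N,\qquad C_0s\le T,\qquad t^*-t_*\le Ds.
$$

\begin{proposition}\label{p2}
For any $D\ge1$ and $\beta>0$ there are $\kappa,s_0>0$ with the following
property. Let $(t,s)$ be $D$-admissible with $s\ge s_0$, and let $\nu$ be the
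uniform measure on a $t$-separated set of $2^{C_0s}$ points. If a Borel set
$S\subset\supp\mu\times\supp\nu$ satisfies
\begin{equation}\label{thin}
|S_x+P_x(s)|\le2^{-\beta s}\qquad\text{for all }x,
\end{equation}
then $(\mu\times\nu)(S)\le2^{-\kappa s}$.
\end{proposition}

\begin{proof}
Put
\begin{gather*}
J_k=t_k+2s,\qquad\delta_k=2^{-J_k},\qquad j_0=\max\{0,\,t_*-(R+2)s\},\\
i_0=T-s-nRs,\qquad t_k'=\min\{t_k,\,t^*-Rs\}.
\end{gather*}
Admissibility gives $t'_k\ge0$, $\sum t_k'\ge i_0+s$, $i_0-nj_0\ge s$ and
$j_1-j_0\le(D+R+4)s$. By Lemma~\ref{l1}(a) for $t'$ and Lemma~\ref{l1}(c), there
is a set $G\subset\supp\mu$ of measure $1-O(2^{-\alpha s})$ such that every
$x\in G$ has the following two properties.
\begin{itemize}
\item[(G1)] No non-zero $(h,p)\in\Z^{n+1}$ satisfies $|h|\le2^{i_0+1}$ and
$|hx_k-p_k|\le2^{2-s-t_k'}$ for all $k$.
\item[(G2)] $N\big(x;2^{i_0},(2^{-j_0},\dots,2^{-j_0})\big)\ll2^{i_0-nj_0}$.
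\end{itemize}

\noindent{\em Step 1: different shifts seldom collide.} For $\zeta\in\R^n$ let
$F(\zeta)$ be the set of $x\in G$ for which there is $(h,p)\in\Z^{n+1}$ with
$$
0<|h|\le2^{i_0},\qquad|hx_k-p_k-\zeta_k|\le\delta_k\quad\text{for all }k.
$$
Take such an $x$ and put $\rho_x=2^{(R-2)s-t^*}/|h|\le1$. If
$x'\in F(\zeta)\cap B(x,\rho_x)$ has the solution $(h',p')$, then on subtracting
we find that
$$
|(h-h')x_k'-(p_k-p_k')|\le2\delta_k+|h|\rho_x\le2^{2-s-t_k'}.
$$
So $(h',p')=(h,p)$, by (G1) at the point $x'$. Choosing $k$ with $t_k=t^*$, we
see that $F(\zeta)\cap B(x,\rho_x)$ lies within $2^{-Rs}\rho_x$ of a hyperplane.
By \eqref{af} and the Besicovitch covering theorem,
$\mu(F(\zeta))\ll2^{-\alpha Rs}$.

Let $c(x,\theta)$ be the $\nu$-measure of the set of $\theta'$ for which some
$|h|\le2^{i_0}$ satisfies $\|hx_k+\theta_k'-\theta_k\|\le\delta_k$ for all $k$.
On $\supp\nu$, the value $h=0$ forces $\theta'=\theta$. Therefore
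$$
\int_G\int c(x,\theta)\,d\nu(\theta)\,d\mu(x)\ll2^{-\alpha Rs}+2^{-C_0s}
\ll2^{-(2n+5)s}.
$$

\noindent{\em Step 2: conditioning on $S$.} Suppose that
$(\mu\times\nu)(S)>2^{-\kappa s}$, where $\kappa<\alpha$ is small and $s$ is
large. Put $M=2^{2+\kappa s}$. Delete from $S$ all pairs with $x\notin G$ or
$c(x,\theta)>2^{-(2n+4)s}$. This removes measure $O(2^{-\alpha s})$. Then delete
every remaining fibre of $\nu$-measure less than $1/M$. What is left is a set
$S'$ of measure at least $1/M$. Let $(X,\Theta)$ have the law $\mu\times\nu$
conditioned on $S'$. This law is at most $M\mu\times\nu$, and the law of $\Theta$
given $X$ is at most $M\nu$.

For $i_0\le i\le T-s$ let $Y^{(i)}$, $p^{(i)}$ and $V^{(i)}$ be the objects of
Proposition~\ref{p1}, and put
$$
\Delta_i=\E\log_2p^{(i)}(Y^{(i)}|X)\ge0.
$$
Take $i=i_0$ and condition on $X=x$. Consider a box with sides $\delta_k$ that
contains a possible value $q_0x+\theta$ of $qx+\Theta$. Every other possible
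value $q'x+\theta'$ in the box has $\theta'$ counted by $c(x,\theta)$, and
$\theta'$ determines $q'$ by (G1). So the box has probability at most
$M2^{-i_0}2^{-(2n+4)s}$. By \eqref{conv}, $p^{(i_0)}\ll M2^{(nR-3)s}$, whence
\begin{equation}\label{upper}
\Delta_{i_0}\le(nR-2)s+O(1).
\end{equation}

\noindent{\em Step 3: the digits of $q$ can be recovered.} Let $i_0\le i\le T-s$.
With probability $1-O(2^{-s})$ the noise satisfies $\|W_k\|\le2^{-t_k-s}$ for all
$k$, and then $Y^{(i)}\in S_X+P_X(s)$. By \eqref{thin},
$$
\PP\big(p^{(i)}(Y^{(i)}|X)<2^{\beta s/2}\big)\ll2^{-\beta s/2}+2^{-s}.
$$
Splitting the range of $h$ into blocks of length $2^{i_0}$, we see from (G2) and
\eqref{conv} that \eqref{start} holds with $A\ll1$. Proposition~\ref{p1} now
gives
$$
\E V^{(i)}\ll2^{-\beta s/2}+2^{-s}
+\frac{\ve(D+R+4)s+C_\ve(2+\kappa s)+1}{\beta s}.
$$
Put $b=3nR$. Choosing $\ve$, then $\kappa$ and then $s_0$, we can ensure that
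$\E V^{(i)}\le1/(b4^b)$.

Suppose that $i\ge i_0+b$, and let $a=\lfloor2^bu\rfloor$ be the number formed by
the leading $b$ binary digits of $q$. By Chebyshev's inequality, with probability
at least $1-1/b$ the number $a$ takes one of three values determined by
$(X,Y^{(i)})$. Its entropy given $(X,Y^{(i)})$ is therefore at most $3$ bits,
whereas its entropy given $X$ is $b$ bits. On the other hand, given $(X,a)$, the
law of $Y^{(i)}$ is a translate of the law of $Y^{(i-b)}$ given $X$. Measuring
information in bits, we obtain
$$
\Delta_{i-b}-\Delta_i=I(a;Y^{(i)}\,|\,X)\ge b-3.
$$
The range $[i_0,T-s]$ contains $\lfloor s/3\rfloor$ consecutive blocks of length
$b$. Hence $\Delta_{i_0}\ge(b-3)\lfloor s/3\rfloor\ge(nR-1)s-O(1)$, which
contradicts \eqref{upper} for large $s$.
\end{proof}

\subsubsection{From the average shift to individual shifts}

Put $\gamma=1/(16(n+1))$.

\begin{proposition}\label{p3}
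For any $D\ge1$ there are $\kappa,s_0>0$ with the following property. Let $(t,s)$
be $D$-admissible with $s\ge s_0$, and let $A,A'\subset\R^n\times\T^n$ be Borel
sets with $A_x+P_x(\gamma s)\subset A_x'$ for all $x$. Then for every $\theta$
outside a union of $2^{C_0s+1}$ $t$-boxes, there are numbers $e_B\ge0$
$(B\in\cB_T)$ with $\sum_B\mu(B)e_B\le2^{-\kappa s}$ such that
\begin{align*}
\mu_B\{x:\theta\in A_x\}&\le\int|A_x'|\,d\mu_B(x)+e_B,\\
\mu_B\{x:\theta\in A_x'\}&\ge\int|A_x|\,d\mu_B(x)-e_B.
\end{align*}
\end{proposition}

\begin{proof}
Put $\rho=2^{-T+2\gamma s}$. Let $\omega_x$ be the law of $qx+z$, where $q\in\Z$
has probability $\rho\,(\sin(\pi\rho q)/\pi\rho q)^2$, each $z_k$ has the Fej\'er
density of order $\lfloor2^{t_k+2\gamma s}\rfloor$, and these variables are
independent. The probability measure $\omega_x$ is symmetric and gives
$P_x(\gamma s)$ mass $1-O(2^{-\gamma s})$. So
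\begin{equation}\label{sand}
1_{A_x}\le1_{A'_x}*\omega_x+O(2^{-\gamma s}),\qquad
1_{A_x}*\omega_x\le1_{A'_x}+O(2^{-\gamma s}).
\end{equation}
By Poisson summation, the Fourier transform of $\omega_x$ is supported on
$$
\cM(x)=\{m\in\Z^n:\ \|m\cdot x\|\le\rho,\ |m_k|\le2^{t_k+2\gamma s}
\text{ for all }k\}.
$$
Let $G$ be the set of $x\in\supp\mu$ such that every non-zero $m\in\cM(x)$ has
$|m|>2^{t^*-s/4}$. Apply Lemma~\ref{l1}(b) with $M_k=2^{t^*-s/4}$ for one $k$
with $t_k=t^*$, and with $M_k=2^{t_k+2\gamma s}$ for the others. This gives
$\mu(G)=1-O(2^{-\alpha s/8})$.

Let $\ell=T+t^*-\lfloor s/2\rfloor\ge T$, and define
$$
g(x,\theta)=1_G(x)\big(1_{A_x}*\omega_x(\theta)-|A_x|\big),\qquad
g_B(\theta)=\int g(x,\theta)\,d\mu_B(x)\quad(B\in\cB_\ell).
$$
Then $|g|\le1$, and $g_B$ is a trigonometric polynomial. If $m$ is one of its
frequencies, then $m\cdot x$ varies by $O(2^{-T+3s/4})$ on $B$. This has two
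consequences.

First, the set $\{x\in B:m\in\cM(x)\}$ lies within
$\rho/|m|\ll2^{-\ell-s/8}$ of a single hyperplane. By \eqref{decay} its
$\mu_B$-measure is $\ll2^{-\alpha s/8}$. The Cauchy--Schwarz inequality and
Parseval's identity give
\begin{equation}\label{L2}
\int_{\T^n}|g_B|^2\,d\theta\ll2^{-\alpha s/8}\sum_m\int|\widehat g(x,m)|^2
\,d\mu_B(x)\le2^{-\alpha s/8}.
\end{equation}

Second, $\|m\cdot x\|\ll2^{-T+3s/4}$ for all $x\in B$, and we also have
$|m_k|\le2^{t_k+3s/4}$. Apply Bernstein's inequality to the bounded sequence
$q\mapsto g_B(\theta+qx)$ and to each coordinate of $\theta$. We obtain
\begin{equation}\label{bern}
|g_B(\theta+y)-g_B(\theta)|\ll2^{-s/4}\qquad(x\in B,\ y\in P_x(s)).
\end{equation}

Put $\beta=\alpha/32$ and
$S=\{(x,\theta):|g_{\cB_\ell(x)}(\theta)|>2^{-\beta s}\}$. For large $s$,
\eqref{bern} shows that $|g_{\cB_\ell(x)}|>2^{-\beta s-1}$ on $S_x+P_x(s)$. So
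\eqref{L2} implies \eqref{thin}. By Proposition~\ref{p2} there is $\kappa_1>0$
such that the function
$$
\Phi(\theta)=\sum_{B\in\cB_\ell}\mu(B)|g_B(\theta)|
$$
has mean at most $2^{-\kappa_1s}+2^{-\beta s}$ on every $t$-separated set of
$2^{C_0s}$ points. A maximal $t$-separated subset of
$\{\Phi>2^{-\kappa_1s}+2^{-\beta s}\}$ thus has fewer than $2^{C_0s}$ points, and
the $t$-boxes centred at them cover this set.

For $\theta$ outside these boxes, since $\cB_\ell$ refines $\cB_T$,
$$
\sum_{B\in\cB_T}\mu(B)\,\Big|\int\big(1_{A_x}*\omega_x(\theta)-|A_x|\big)\,
d\mu_B(x)\Big|\le\Phi(\theta)+1-\mu(G)\ll2^{-\kappa_1s}+2^{-\beta s}.
$$
The same argument applies to $A'$, and \eqref{sand} finishes the proof.
\end{proof}

\subsubsection{A zero--one law for boxes}

For a vector $r=(r_0,r_1,\dots,r_n)$ of non-negative integers with $r_0\ge3$, put
$v(r)=2^{r_0-r_1-\dots-r_n}$ and define the following subsets of $\T^n$:
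\begin{align*}
A_r^-(x)&=\{qx+z:\ 5\cdot2^{r_0-2}\le q\le7\cdot2^{r_0-2},\ |z_k|\le2^{-r_k-1}\},\\
A_r(x)&=\{qx+z:\ 2^{r_0}\le q<2^{r_0+1},\ |z_k|\le2^{-r_k}\},\\
A_r^+(x)&=\{qx+z:\ |q|\le2^{r_0+2},\ |z_k|\le2^{1-r_k}\}.
\end{align*}
Clearly $|A_r^+(x)|\ll v(r)$. We write $|\cdot|_1$ for the $\ell^1$-norm, and
$$
v(r,r')=v(r)v(r')+2^{-|r-r'|_1/4}\sqrt{v(r)v(r')}.
$$

\begin{lemma}\label{l2}
For every $r$ with $v(r)\le1$ and every $c\ge1$ there is a Borel set $G_r(c)$ of
$\mu$-measure $1-O(c^{-\alpha})$ on which, for all $r'$,
$$
|A_r^-(x)|\ge v(r)/(4c),\qquad|A_r^+(x)\cap A_{r'}^+(x)|\ll c\,v(r,r').
$$
\end{lemma}

\begin{proof}
For a vector $a=(a_0,\dots,a_n)$ of non-negative integers with $a_k\le r_k$ for
$k\ge1$, write $N_a(x)=N(x;2^{r_0+a_0},(2^{a_k-r_k})_k)$. Let $G_r(c)$ be the set
on which
$$
N_a(x)\le c\,(2^{|a|_1}v(r)+2^{|a|_1/4})\qquad\text{for all such }a.
$$
Its measure is estimated by Lemma~\ref{l1}(c) with $\lambda\asymp c2^{|a|_1/4}$,
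summed over $a$.

Let $x\in G_r(c)$. The boxes that make up $A_r^-(x)$ have total volume at least
$v(r)/2$, and they cover no point more than $N_0(x)\le2c$ times. This gives the
first inequality. For the second, take $a_0=(r_0'-r_0)^+$ and
$a_k=(r_k-r_k')^+$. Count the intersecting pairs of boxes according to the
difference of their centres. Dilating a symmetric box by a bounded factor
increases its number of lattice points by at most a bounded factor, so
$$
|A_r^+(x)\cap A_{r'}^+(x)|\ll\lambda N_a(x),\qquad
\lambda:=2^{\min(r_0,r_0')-\sum_k\max(r_k,r_k')}.
$$
Finally, $\lambda=2^{-|r-r'|_1/2}\sqrt{v(r)v(r')}$, $\lambda2^{|a|_1}=v(r')$ and
$|a|_1\le|r-r'|_1$.
\end{proof}

\begin{proposition}\label{p4}
There are sets $E_0\subset\R$ and $E\subset\R^n$ of Hausdorff dimension zero with
the following property. Let $\eta\ge0$, and let $\cR$ be any set of vectors $r$
satisfying
\begin{equation}\label{range}
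\min_{k\ge1}r_k\ge\eta(r_1+\dots+r_n),\qquad r_0^{-n-2}\le v(r)\le1.
\end{equation}
Suppose either that $\theta_1,\dots,\theta_n\notin E_0$, or that $\eta>0$ and
$\theta\notin E$.
\begin{itemize}
\item[\rm(a)] If $\sum_{r\in\cR}v(r)<\infty$, then for $\mu$-almost every $x$
there are only finitely many $r\in\cR$ with $\theta\in A_r(x)$.
\item[\rm(b)] If $\sum_{r\in\cR}v(r)=\infty$, then for $\mu$-almost every $x$
there are infinitely many $r\in\cR$ for which some integer $q$ satisfies
\begin{equation}\label{hit}
2^{r_0}\le q<2^{r_0+1},\qquad\|qx_k-\theta_k\|<2^{1-r_k}\quad(1\le k\le n).
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
{\em The exceptional sets.} Given $\theta$ and $c$, write
$F_r=\{x\in G_r(c):\theta\in A_r(x)\}$. Fix a large constant $C_1=C_1(n)$. Call
$\theta$ {\em $(\kappa,t)$-regular} if there are numbers $e_B\ge0$ $(B\in\cB_T)$
with $\sum\mu(B)e_B\le2^{-\kappa T}$ such that
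\begin{align}
\mu_B\{x:\theta\in A_r(x)\}&\le C_1v(r)+e_B,\label{R1}\\
\mu_B(F_r)&\ge v(r)\mu_B(G_r(c))/(4c)-e_B,\label{R2}\\
\mu_B(F_r\cap F_{r'})&\le C_1c\,v(r,r')+e_B\label{R3}
\end{align}
for all integers $1\le c\le T$ and all $r,r'$ with $v(r),v(r')\le1$ that lie
within $\ell^1$-distance $\kappa T$ of $(T,t_1,\dots,t_n)$. Let $\cD(\kappa,t)$
be the set of $\theta$ that are not $(\kappa,t)$-regular. It shrinks as $\kappa$
decreases.

Let $0<\sigma\le1/C_0$, and take $s=\lfloor\sigma T\rfloor$ and $D=2/\sigma$. If
$\kappa<\gamma\sigma$ and $T$ is large, then $(t,s)$ is $D$-admissible, and for
all $r$ as above
$$
A_r^-(x)+P_x(\gamma s)\subset A_r(x),\qquad A_r(x)+P_x(\gamma s)\subset A_r^+(x).
$$
Apply Proposition~\ref{p3} to the pairs $(A_r,A_r^+)$, $(A_r^-,A_r)$ and
$(A_r\cap A_{r'},A_r^+\cap A_{r'}^+)$, the last two restricted to $x\in G_r(c)$.
There are $T^{O(1)}$ such pairs, and we add up their errors. In view of
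Lemma~\ref{l2}, there is $\kappa=\kappa(\sigma)>0$ such that
\begin{equation}\label{cover}
\cD(\kappa,t)\ \text{ is covered by }2^{2C_0\sigma T}\ t\text{-boxes whenever }T
\text{ is large.}
\end{equation}

Let $\pi_t$ be the projection onto a coordinate $k$ with $t_k=t^*$. Define the
periodic sets
$$
E=\bigcup_{m\in\N}\ \bigcap_{\kappa>0}\ \limsup_{t:\ t_*\ge T/m}\cD(\kappa,t),
\qquad E_0=\bigcap_{\kappa>0}\ \limsup_t\,\pi_t\cD(\kappa,t).
$$
There are at most $(T+1)^n$ vectors $t$ with a given $T$. If $t_*\ge T/m$, a
$t$-box has diameter $\ll2^{-T/m}$. So by \eqref{cover} the $m$-th set in the
union has dimension at most $2C_0\sigma m$. Similarly $\dim E_0\le2C_0\sigma n$,
because $t^*\ge T/n$. As $\sigma$ is arbitrarily small, $\dim E=\dim E_0=0$.

Under either hypothesis on $\theta$, there is $\kappa>0$ such that $\theta$ is
$(\kappa,t)$-regular for all but finitely many $t$ with $t_*\ge\eta T$. Fix this
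$\kappa$. Note that for $r\in\cR$ and $t=(r_1,\dots,r_n)$, condition
\eqref{range} gives $T=r_0+O(\log r_0)$.

\medskip

\noindent{\em Part (a).} With this $t$, averaging \eqref{R1} over $B$ gives
$\mu\{x:\theta\in A_r(x)\}\le C_1v(r)+2^{-\kappa T}$ for all but finitely many
$r\in\cR$. This is summable over $\cR$, and the Borel--Cantelli lemma applies.

\medskip

\noindent{\em Part (b).} Let $\delta>0$ be small in terms of $\kappa$. The
vectors $r/r_0$ lie in a bounded set. So after passing to a subset of $\cR$ on
which the series still diverges, we may assume that they are within $\delta$ of
each other. Split $\cR$ into finite blocks according to the integer part of
$\log r_0/\log(1+\delta)$. Two members of a block differ by $O(\delta r_0)$. To
each non-empty block attach $t=(r_1,\dots,r_n)$, for one of its members $r$.
After discarding finitely many blocks, every block lies within $\kappa T$ of its
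$(T,t_1,\dots,t_n)$, and $\theta$ is $(\kappa,t)$-regular.

Keep only the blocks in a suitable residue class, and delete members from any
block on which the sum of $v(r)$ exceeds $2$. We obtain blocks
$\cR_1,\cR_2,\dots$, with attached values $T_1,T_2,\dots$, such that
$$
T_{m+1}\ge5T_m,\qquad
T_m^{-n-2}\ll\lambda_m:=\sum_{r\in\cR_m}v(r)\le2,\qquad\sum_m\lambda_m=\infty.
$$
By the inequality of arithmetic and geometric means,
$\sum_{r,r'\in\cR_m}v(r,r')\ll\lambda_m$.

Fix a large integer $c$. Call $B\in\cB_{T_m}$ {\em good} if
$\sum_{r\in\cR_m}v(r)\mu_B(G_r(c))\ge\lambda_m/2$. By Lemma~\ref{l2} and Markov's
inequality, the cubes that are not good have total measure at most some
$\ve_c\ll c^{-\alpha}$. It follows that
\begin{equation}\label{good}
\sum_{m:\ \cB_{T_m}(x)\text{ good}}\lambda_m=\infty
\end{equation}
outside a set of measure at most $\ve_c$. Indeed, otherwise this series would be
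bounded on a set of measure greater than $\ve_c$, and integrating over that set
would give $\sum\lambda_m<\infty$.

Since $\sum_m2^{-\kappa T_m}/\lambda_m<\infty$, for almost every $x$ the errors
at the cubes $B=\cB_{T_m}(x)$ satisfy $e_B=o(\lambda_m/(\#\cR_m)^2)$; here we use
that $\#\cR_m\le T_m^{O(1)}$, so that the series remains convergent when its
terms are multiplied by $(\#\cR_m)^2$. If such a cube is good and $m$ is large,
then \eqref{R2}, \eqref{R3} and the Cauchy--Schwarz inequality give
$$
\mu_B\Big(\bigcup_{r\in\cR_m}F_r\Big)\ge
\frac{\big(\sum_r\mu_B(F_r)\big)^2}{\sum_{r,r'}\mu_B(F_r\cap F_{r'})}
\gg\frac{\lambda_m}{c^3}.
$$

Let $H_m$ be the union of the cubes of $\cB_{T_{m+1}}$ that meet
$\bigcup_{r\in\cR_m}F_r$. For large $m$ we have $r_0+r_k\le3T_m$ on $\cR_m$,
while these cubes have diameter $\ll2^{-5T_m}$. So every $x\in H_m$ satisfies
\eqref{hit} for some $r\in\cR_m$ and some $q$. By \eqref{good},
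$\sum_m\mu(H_m\,|\,\cB_{T_m})=\infty$ on a set of measure at least $1-\ve_c$. By
L\'evy's conditional Borel--Cantelli lemma, almost every point of that set lies
in infinitely many $H_m$. It remains to let $c\to\infty$.
\end{proof}

We prove Theorem~\ref{t1} with the sets $E_0$ and $E$ of Proposition~\ref{p4}. As
$\psi$ is monotonic, the series in the theorem converges if and only if
$\sum_ll^{n-1}2^l\psi(2^l)$ does.

\subsubsection{Proof: the convergence case}

We may increase $\psi$ so that $\psi(q)\ge1/(q\log^{n+1}2q)$. For each large $l$,
let $\cR$ contain all $r$ with
$$
r_0=l,\qquad r_1+\dots+r_n=\lfloor-\log_2\psi(2^l)\rfloor-n.
$$
There are $O(l^{n-1})$ of these, and $v(r)\asymp2^l\psi(2^l)\to0$. Thus
\eqref{range} holds with $\eta=0$, and $\sum v(r)<\infty$.

Suppose that $2^l\le q<2^{l+1}$ and $\prod\|qx_k-\theta_k\|<\psi(q)$. The numbers
$\lfloor-\log_2\|qx_k-\theta_k\|\rfloor\in\N\cup\{\infty\}$ then have sum at
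least $-\log_2\psi(2^l)-n$. By decreasing them we obtain $r\in\cR$ with $r_0=l$
and $\theta\in A_r(x)$. Proposition~\ref{p4}(a) shows that
$\mu(\cS_n^\times(\psi;\theta))=0$.

\subsubsection{Proof: the divergence case}

We may decrease $\psi$ so that $\psi(q)\le1/q$, since the condensed series still
diverges. For each large $l$, let $\cR$ contain all $r$ with
$$
r_0=l,\qquad r_1+\dots+r_n=\lceil-\log_2\psi(2^{l+1})\rceil+n
$$
that satisfy the first condition in \eqref{range} with $\eta=1/(2n)$. There are
$\gg l^{n-1}$ of these, and $2^l\psi(2^{l+1})\ll v(r)\le1$. Discard the values of
$l$ for which $v(r)<l^{-n-2}$. They contribute a finite amount to the condensed
series, so $\sum v(r)=\infty$. Every solution of \eqref{hit} satisfies
$\prod\|qx_k-\theta_k\|<\psi(2^{l+1})\le\psi(q)$. Proposition~\ref{p4}(b) gives
$\mu(\cS_n^\times(\psi;\theta))=1$, and Theorem~\ref{t1} is proved.

\section{Simultaneous approximation with weights}

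A {\em weight} is a vector $w=(w_1,\dots,w_n)$ of positive numbers with sum $1$.
Let $\cS_n(w,\psi;\theta)$ be the set of $x\in\R^n$ for which
$$
\max_k\|qx_k-\theta_k\|^{1/w_k}<\psi(q)
$$
has infinitely many solutions $q\in\N$. Its Lebesgue measure is governed by the
series $\sum\psi(q)$. For a general absolutely friendly measure, equal weights
and $\theta=0$, Pollington and Velani \cite{PV} gave a sufficient condition for
measure zero, in terms of a series that depends on $\alpha$. The exact law of
\cite{BHZ2} for self-similar measures also concerns equal weights. Weighted laws
have since been proved for measures with a product structure, by Aggarwal and
Gorodnik \cite{AG} and by Zhang \cite{Zhang}.

\medskip

\textbf{Problem 2:} \textit{Obtain a weighted Khintchine theorem for an arbitrary
absolutely friendly measure.}

\medskip

\noindent Here no condition on the individual coordinates of $\theta$ is needed,
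and one exceptional set serves for all weights.

\begin{theorem}\label{t2}
Let $\mu$ be an absolutely friendly measure on $\R^n$. There is a set
$E\subset\R^n$ of Hausdorff dimension zero such that for every $\theta\notin E$,
every weight $w$ and every approximating function $\psi$
$$
\mu\big(\cS_n(w,\psi;\theta)\big)=
\left\{\begin{array}{ll}
0&\text{if}\quad\sum_{q=1}^\infty\psi(q)<\infty,\\[2ex]
1&\text{if}\quad\sum_{q=1}^\infty\psi(q)=\infty.
\end{array}\right.
$$
\end{theorem}

\noindent{\em Remark 2.1.} The convergence case of Theorem~\ref{t1} involves
boxes that are of unit size in some directions. Such boxes cannot tell apart
shifts that differ only in those directions. This is why our proof of that case,
unlike the proof below, needs a condition on each coordinate of $\theta$.

\subsection{Proof of Theorem \ref{t2}}

We take $E$ from Proposition~\ref{p4} and put $\eta=\frac12\min w_k$. In both
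cases $\cR$ has at most one member for each large value of $r_0$.

\subsubsection{Proof: the convergence case}

We may assume that $\psi(q)\ge1/(q\log^{n+1}2q)$. Put
$r_k=\lfloor-w_k\log_2\psi(2^{r_0})\rfloor$. Then
$v(r)\asymp2^{r_0}\psi(2^{r_0})$ is summable, and \eqref{range} holds for large
$r_0$. If $x\in\cS_n(w,\psi;\theta)$, then $\theta\in A_r(x)$ for infinitely many
of these $r$. By Proposition~\ref{p4}(a), such $x$ form a $\mu$-null set.

\subsubsection{Proof: the divergence case}

We may assume that $\psi(q)\le1/q$. Put
$r_k=\lceil-w_k\log_2\psi(2^{r_0+1})\rceil+1$, so that
$2^{r_0}\psi(2^{r_0+1})\ll v(r)\le1$. Discard the $r$ with $v(r)<r_0^{-n-2}$. The
rest satisfy \eqref{range} for large $r_0$, and $\sum v(r)=\infty$. A solution of
\eqref{hit} satisfies $\|qx_k-\theta_k\|<\psi(q)^{w_k}$ for all $k$, so
Proposition~\ref{p4}(b) completes the proof.

\section{Inhomogeneous badly approximable points}

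For a weight $w$ and a shift $\theta$ let
$$
\bad(w;\theta)=\Big\{x\in\R^n:\ \inf_{q\in\N}\,q\max_k\|qx_k-\theta_k\|^{1/w_k}>0
\Big\},
$$
and write $\bad(\theta)$ when all the $w_k$ are equal. These sets are large. In
\cite{BV} it is proved that they have full dimension in the plane, and it is
observed there that the same holds for intersections over countably many shifts.
Einsiedler and Tseng \cite{ET} showed that $\bad(\theta)$ is winning for
Schmidt's game on the support of any absolutely friendly measure. In the opposite
direction, Theorem~\ref{t2} with $\psi(q)=1/(q\log2q)$ shows that
$\mu(\bad(w;\theta))=0$ for every $w$ and every $\theta\notin E$. As this uses
only one function $\psi$, the example in Remark 1.2 leaves room for a smaller
exceptional set.

\medskip

\textbf{Problem 3:} \textit{For how many shifts $\theta$ can a given absolutely
friendly measure assign positive mass to $\bad(\theta)$?}

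\begin{theorem}\label{t3}
If $\mu$ is an absolutely friendly measure on $\R^n$, then $\mu(\bad(\theta))=0$
for all but countably many $\theta\in\R^n$.
\end{theorem}

\noindent{\em Remark 3.1.} Any countable set of shifts can be made exceptional.
By \cite{ET} the corresponding intersection of sets $\bad(\theta)$ is winning.
Against a winning strategy, let the opponent choose at each turn among $n+1$
small balls centred at the vertices of a regular simplex. The outcomes form a
Cantor set inside the intersection, and its natural measure is absolutely
friendly. Theorem~\ref{t3} shows that no intersection over uncountably many
shifts carries such a measure.

\subsection{Proof of Theorem \ref{t3}}

For $a\in\N$ let $F_a(\theta)$ be the set of $x$ with
$q\max_k\|qx_k-\theta_k\|^n>2^{1-a}$ for all $q\in\N$. These sets exhaust
$\bad(\theta)$. If the theorem is false, there are $a\in\N$ and $\ve>0$ such that
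$\mu(F_a(\theta))>\ve$ for infinitely many $\theta\in\T^n$.

Choose $c$ so that the sets $G_r(c)$ of Lemma~\ref{l2} have measure at least
$1-\ve/2$, and put $c_1=2^{-a}/(4c)$. Take $\kappa$ and $s_0$ from
Proposition~\ref{p3} with $D=1$. Fix $s\ge s_0$ so large that $\gamma s\ge a+3$
and $2^{-\kappa s}<c_1\ve/4$. Now select $2^{C_0s+1}+1$ of our shifts.

Let $l$ be a large integer and put
$$
t=(l,\dots,l),\qquad T=nl,\qquad r=(T-a,l,\dots,l).
$$
For large $l$ the pair $(t,s)$ is $1$-admissible, and no $t$-box contains two of
the selected shifts. By the martingale convergence theorem we may also assume
that, for each selected $\theta$, the set $F=F_a(\theta)$ satisfies
\begin{equation}\label{dens}
\sum_{B\in\cB_T}\mu(B\cap F)\,(1-\mu_B(F))<c_1\ve/4.
\end{equation}

Since $\gamma s\ge a+3$, we have $A_r^-(x)+P_x(\gamma s)\subset A_r(x)$. At least
one selected $\theta$ avoids the exceptional boxes of Proposition~\ref{p3} for
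this pair of sets. If $x\in F$, then $\theta\notin A_r(x)$. So for this $\theta$,
Proposition~\ref{p3} and Lemma~\ref{l2} give
$$
1-\mu_B(F)\ge\mu_B\{x:\theta\in A_r(x)\}\ge c_1\mu_B(G_r(c))-e_B
\qquad(B\in\cB_T).
$$
Multiply by $\mu(B\cap F)$ and sum over $B$. The left hand side of \eqref{dens}
is then at least $c_1(\mu(F)-\ve/2)-2^{-\kappa s}>c_1\ve/4$. This contradiction
proves the theorem. \hfill$\boxtimes$

\end{document}
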